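\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}\newcommand{\GG}{\mathbf G}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cT}{\mathcal T}
\newcommand{\hL}{\widehat{\mathcal L}}
\newcommand{\Cor}{\operatorname{Cor}}\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\lra}{\longrightarrow}

\title{The image of the polylogarithmic regulator in arbitrary weight}
\author{Claude}
\date{Autonomous unpublished manuscript}
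\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

{\bf 1. Two regulators}. Let $X$ be an integral variety over a subfield $k\subset\C$. Put $F=k(X)$ and $\eta={\rm Spec}\,F$. All abelian groups in this paper are tensored with $\Q$. Beilinson [B] defined the regulator
$$r_B:K_{2n-i}(F)\lra H^i_{\cD}(\eta,\R(n)):=\varinjlim_{U\subset X}H^i_{\cD}(U_\C,\R(n)).$$
The main theorem of Goncharov's paper [G] is an explicit morphism $r$ from the polylogarithmic complex $\Gamma(F,n)$ to the Deligne complex, written in terms of the classical polylogarithms. It gives a second map with the same target:
$$r:H^i\Gamma(F,n)\lra H^i_{\cD}(\eta,\R(n)).$$
That theorem does not relate $r$ to $K$-theory. Conjecture 2.7 in [G] predicts that the two maps have the same image. We prove this at the generic point in the top three degrees of every weight, and we prove one inclusion in the next degree.

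\begin{theorem}\label{main}
Let $X$ be as above, of any dimension, and let $1\le i\le n$.

(a) If $i\ge n-3$, the image of $r$ contains the image of $r_B$.

(b) If $i\ge n-2$, the two images coincide.
\end{theorem}

Neither the Beilinson--Soul\'e vanishing conjecture nor the rank conjecture is assumed. If $\dim X=d$, the middle cohomology of $X$ corresponds to $i=d+1$. So at the generic point its regulators in the four weights $d+1,\dots,d+4$ are given by the formula of [G], evaluated on cocycles defined over $F$ itself.

\medskip
{\bf 2. Earlier results}. The inclusion (a) is called ``surjectivity'' in [G], where it is reported for $n\le3$ and announced for $n=4$, $i>1$. Goncharov and Rudenko [GR] proved it for $n=4$ and all $i$. For $i=n$ both maps come from Milnor $K$-theory. For $i=n-1$, Bolbachan [Bo] proved that $H^{n-1}\Gamma(F,n)$ is isomorphic to motivic cohomology. Thus the principal new cases of (a) are $i=n-2$ and $i=n-3$ for all $n\ge5$. The first of them concern $K_7$ of surfaces and $K_8$ of curves.

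In the opposite direction, de Jeu [J1] constructed maps from versions of the polylogarithmic complexes to $K$-theory, in general under vanishing assumptions. In [J2] he obtained equality of the images for $K_4$ and $K_6$ of curves over number fields.

Kupers, Rudenko and Sierra [KRS1] described the cohomology of the weight three complex. In [KRS2] they map graded pieces of the rank filtration on $K$-theory to the cohomology of a Lie coalgebra of multiple polylogarithms. Our Theorem \ref{universal}(i) is related to these maps, and to the constructions of Chern classes by higher logarithms in [G3] and [HY]. Its proof is independent of them.

\medskip
{\bf 3. The method}. We first write $r$ as the integral over an interval of a product of $1$-forms. These forms are the coefficients of Goncharov's twistor connection (cf.\ [G4], [GR, s.\ 8]), so $r$ extends to multiple polylogarithms. Next we prove a projective bundle formula for multiple polylogarithms at the generic points of the simplicial variety $BGL_N$. Grothendieck's construction then gives Chern classes in all weights. The first four components of such a class can be made classical by using the known identities of weight at most four. This proves (a). The remaining inclusion in (b) reduces to the motivic cohomology of $M_{0,4}$ and $M_{0,5}$ over $\Q$.

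\medskip
{\bf 4. Remarks}. We do not prove the whole conjecture. In degrees $i\le n-4$ we represent every class in the image of $r_B$ by multiple polylogarithms only. To make these classical in degree $n-4$, our proof would need the weight five case of Goncharov's freeness conjecture. To extend (b) to $i=n-3$, it would need control of the syzygies among five-term relations. We work at the generic point, as the main theorem of [G] does, and do not treat the global complexes $\Gamma(X;n)$.

\section{The main result}

{\bf 1. Polylogarithmic complexes}. We use the inductively defined groups $\cB_m(F)$ of [G, s.\ 2.2]. The complex $\Gamma(F,n)$ is
$$\cB_n\to\cB_{n-1}\otimes F^*\to\dots\to\cB_2\otimes\Lambda^{n-2}F^*\to\Lambda^nF^*$$
in degrees $[1,n]$. Here $\delta\{f\}_m=\{f\}_{m-1}\otimes f$ for $m\geq3$, and $\delta\{f\}_2=(1-f)\wedge f$. The following properties come with the definition ([G1], [G2]).
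\begin{itemize}
\item The kernel of $\delta$ on $\cB_m$, $m\ge2$, is the same for $F$ and for $F(t)$.
\item A discrete valuation gives a specialization map on $\cB_m$.
\item One has $\{f^2\}_m=2^{m-1}(\{f\}_m+\{-f\}_m)$. In particular, the symbols with $f\ne0,1,\infty$ span $\cB_m$ for $m\ge2$. We use only these symbols.
\end{itemize}

{\bf 2. The map $r$}. For a smooth variety $U$, let $\cA^\bullet(U)$ be the algebra of smooth complex forms on $U(\C)$. Let $\Fil^n\subset\cA^\bullet(U)$ be the $n$-th step of the Hodge filtration on the forms with logarithmic singularities at infinity [Bu]. Put $\pi_n\omega=\frac12(\omega+(-1)^{n-1}\bar\omega)$. Deligne cohomology is computed by the functorial complex
$$\cD^i(U,n)=\cA^{i-1}_\R(U)(n-1)\oplus(\Fil^n)^i,\qquad D(\varphi,\omega)=(d\varphi+\pi_n\omega,\,-d\omega).$$
Define $\beta_k$ by $\sum\beta_kx^k=2x/(e^{2x}-1)$. For $m\ge2$ and $k\ge1$ set
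$$\hL_m(z)=\pi_m\sum_{j=0}^{m-1}\beta_j\,{\rm Li}_{m-j}(z)\log^j|z|,\qquad \hL_{m,k}(z)=\hL_m(z)\log^{k-1}|z|\;d\log|z|,$$
$$\hL_{1,k}(z)=\log^{k-1}|z|\,\bigl(\log|z|\,d\log|1-z|-\log|1-z|\,d\log|z|\bigr).$$
Introduce a variable $t\in[-1,1]$ and the closed $1$-form
$$\theta(g)=\log|g|\,dt+t\,d\log|g|+{\rm i}\,d\arg g.$$
Given $g_1,\dots,g_j$, define forms $A_p$ and $A'_p$ by
$$\theta(g_1)\wedge\dots\wedge\theta(g_j)=\sum_{p\ge0}t^pA_p+dt\wedge\sum_{p\ge1}t^{p-1}A'_p.$$
They are the weighted alternations of [G, s.\ 2.6]. In this notation Goncharov's map is
\begin{align}
r(\{f\}_m\otimes g_1\wedge\dots\wedge g_j)&=\Bigl(\hL_m(f)\sum_{p\ge0}\frac{A_{2p}}{2p+1}+\sum_{k=1}^{m-1}\sum_{p\ge1}\beta_{k,p}\,\hL_{m-k,k}(f)\wedge A'_p,\ \ 0\Bigr),\label{r1}\\
r(g_1\wedge\dots\wedge g_n)&=\Bigl(-\sum_{p\ge0}\frac{A'_{2p+1}}{2p+1},\ \ d\log g_1\wedge\dots\wedge d\log g_n\Bigr).\label{r2}
\end{align}
By [G, s.\ 2.5], the coefficients are determined by
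\begin{equation}\label{rec}
\beta_{k,1}=-\beta_{k+1},\qquad p\,\beta_{k+1,p}=-\beta_{k,p+1}-\frac{\beta_{k+1}}2\int_{-1}^1t^p\,dt .
\end{equation}

{\bf 3. Correlators}. Let $U$ be smooth and geometrically connected over $\Q$. Consider the admissible variations of mixed $\Q$-Hodge--Tate structures on $U(\C)$ with constant weight graded quotients. Let $\LL^H(U)$ be the graded Lie coalgebra of this Tannakian category. It consists of framed variations modulo products. For $K=\Q(U)$, let $\LL^H(K)$ be the limit over the nonempty open subsets of $U$. We write $[g]\in\LL^H_1(K)$ for the Kummer class of $g\in K^*$.

The fundamental group of the punctured line provides the {\it correlators}
$$\Cor(x_0,\dots,x_m)\in\LL_m^H(K),\qquad x_j\in K,$$
see [G4], [GR, s.\ 2], [CMRR]. They are cyclically symmetric and invariant under translations, and they vanish when all entries are equal. For $x\neq y$ one has $\Cor(x,y)=[x-y]$. For $m\ge2$ they are invariant under scaling by $K^*$, and $\Cor(0,\dots,0,x)=0$. With indices modulo $m+1$,
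\begin{equation}\label{cob}
\delta\Cor(x_0,\dots,x_m)=\sum_{j=0}^m\sum_{a=1}^{m-1}\Cor(x_j,\dots,x_{j+a})\wedge\Cor(x_j,x_{j+a+1},\dots,x_{j+m}).
\end{equation}
A correlator is defined on any open set where the nonzero differences $x_a-x_b$ are units, and there it commutes with pull-backs.

Let $\LL(K)$ be the span of the correlators. It is a Lie coalgebra with $\LL_1(K)=K^*$. Let $C(K)=\Lambda^\bullet\LL(K)$ be its cochain algebra, and $C(K,n)$ the part of weight $n$.

The class of the polylogarithm variation is $\ell_m(f)=-\Cor(1,0,\dots,0,f)$, with $m-1$ zeros. So $\ell_1(f)=-[1-f]$, and for $m\ge2$
$$\delta\ell_m(f)=\ell_{m-1}(f)\wedge[f],\qquad\ell_m(1/f)=(-1)^{m-1}\ell_m(f).$$
The Hodge realization [G, s.\ 2.8] gives a morphism of complexes
$$\ell:\Gamma(K,n)\lra C(K,n),\qquad\{f\}_m\otimes g_1\wedge\dots\wedge g_j\longmapsto\ell_m(f)\wedge[g_1]\wedge\dots\wedge[g_j],$$
which is minus the identity on $\Lambda^nK^*$.

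Let $d\log$ denote the algebra map on $C(K)$ which sends $[g]$ to $d\log g$ and kills $\LL_m$ for $m\geq2$. It kills coboundaries, by (\ref{cob}) for $m=2$.

\begin{proposition}\label{extension}
There is a morphism of complexes $R:(\Lambda^\bullet\LL^H(U))_n\to\cD(U,n)$, functorial in $U$, whose $\Fil^n$-component is $-d\log$ and which satisfies $R\circ\ell=r$.
\end{proposition}

The existence of a regulator on $\Lambda^\bullet\LL^H$ is due to Goncharov ([G, Theorem 2.8], [GR, s.\ 8]). We need its exact agreement with (\ref{r1}) and (\ref{r2}), so we give a proof in s.\ 4.1.

\medskip
{\bf 4. Main result: the universal form}. Let $G=GL_N$ over $\Q$. Let $B_q=G\backslash G^{q+1}$ be the variety of configurations of $q+1$ frames in an $N$-dimensional space, so that $B_\bullet=BG$. The fields $K_q=\Q(B_q)$ are purely transcendental over $\Q$. Forgetting a frame gives an embedding $K_{q-1}\to K_q$. We write $\partial$ for the alternating sum of the induced maps.

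By Lemma \ref{generic} below, the complex $\Tot\cD(K_\bullet,n)$ formed at the generic points computes $H^*_\cD(BG,\R(n))$.

\begin{theorem}\label{universal}
Let $N\ge n$. There is a cocycle $c=(c_q)$ in $\Tot C(K_\bullet,n)$, with $c_q\in C^{2n-q}(K_q,n)$ for $n\le q\le2n-1$, such that:

(i) $R(c)$ represents the universal Chern class in $H^{2n}_\cD(BG,\R(n))$.

(ii) For $q\le n+3$ one has $c_q=\ell(\gamma_q)$, where $\gamma_q\in\Gamma^{2n-q}(K_q,n)$ and $\delta\gamma_q=\pm\partial\gamma_{q-1}$.
\end{theorem}

Here $\gamma_{n-1}=0$. Part (i) is proved in Section 3, and part (ii) in s.\ 4.2. Theorem \ref{main} is proved in ss.\ 4.3--4.4.

\section{Chern classes via correlators}

{\bf 1. Generic simplices}. Let $Z$ be a point or $\PP^{N-1}$, and put $B_q(Z)=G\backslash(G^{q+1}\times Z)$. The next lemma is a form of the usual general position argument in the homology of linear groups.

\begin{lemma}\label{generic}
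Suppose given nonempty open sets $V_q\subset B_q(Z)$ for $q\le Q$. Then there are nonempty open sets $U_q\subset V_q$, preserved by the face maps, such that for every local $\Q$-algebra $A$ the map
$$\Q[U_\bullet(A)]\lra\Q[B_\bullet(Z)(A)]$$
is bijective on homology in degrees less than $Q$. Consequently, restriction to the generic points does not change the de Rham or the Deligne cohomology of $B_\bullet(Z)$.
\end{lemma}

{\bf Proof}. Each injection $\{0,\dots,q\}\to\{0,\dots,Q\}$ gives a map $G^{Q+1}\times Z\to B_q(Z)$. Let $W_Q$ be the intersection of the preimages of the $V_q$ under all these maps. It is stable under $G$ and under permutations of the frames. Let $W_q\subset G^{q+1}\times Z$ be its projection, which is open, and put $U_q=G\backslash W_q$. All face maps $W_{q+1}\to W_q$ are surjective. Moreover $W_{-1}=Z$, since $Z$ is homogeneous.

Given finitely many $w\in W_q(A)$ with $q<Q$, there is $g\in G(\Q)$ such that every $(g,w)$ lies in $W_{q+1}(A)$. Indeed, this is a nonempty open condition over the residue field of $A$, and $G(\Q)$ is Zariski dense. So cycles can be coned off. Thus, up to degree $Q$, the complex $\Q[W_\bullet(A)]$ is a resolution of $\Q[Z(A)]$ by free $G(A)$-modules. Its coinvariants are $\Q[U_\bullet(A)]$. Hence both complexes in the statement compute $H_q(G(A),\Q[Z(A)])$ for $q<Q$.

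It follows that the cone of $\Q[U_\bullet]\to\Q[B_\bullet(Z)]$, as a complex of Zariski sheaves on smooth $\Q$-schemes, has no homology below degree $Q$. The complexes $\cA^\bullet$ and $\cD(n)$ satisfy Zariski descent and lie in nonnegative degrees. So restriction to $U_\bullet$ is bijective on their cohomology in degrees less than $Q-1$. It remains to pass to the limit over the $V_q$, with $Q$ large. \qed

\medskip
{\bf 2. Correlators of linear forms}. Let $K=K_q$, let $E$ be an $N$-dimensional $K$-vector space, and let $K'=K(\PP(E))$. Define $\LL'\subset\LL(K')$ as the span of the elements
$$\Cor(\lambda_0/\mu,\dots,\lambda_m/\mu),\qquad\lambda_j\in E^*,$$
where $\mu\in E^*$ is nonzero. By scaling invariance, and by multiplicativity in weight one, $\LL'$ does not depend on $\mu$. By (\ref{cob}) it is a Lie coalgebra. It contains $\LL(K)$.

Let $O^\bullet\subset\Omega^\bullet_{K'/K}$ be the $\Q$-algebra generated by the forms $d\log(\lambda/\mu)$. It vanishes in degrees at least $N$.

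\begin{lemma}\label{fibre}
The map $d\log:\Lambda^\bullet(\LL'/\LL(K))\to O^\bullet$ is a quasi-isomorphism, where $O^\bullet$ has zero differential.
\end{lemma}

{\bf Proof}. Choose affine coordinates $u_1,\dots,u_{N-1}$ on $\{\mu\ne0\}$. Let $S_j$ be the set of affine-linear functions of $u_1,\dots,u_j$ over $K$. Let $\LL^{(j)}$ be the span of the correlators with entries in $S_j$. We claim that $\LL^{(j)}/\LL^{(j-1)}$ is the cofree Lie coalgebra on the elements $[u_j-a]$, $a\in S_{j-1}$.

The orders along the divisors $u_j=a$ define a map in weight one. It extends uniquely to a morphism $\sigma$ from $\LL^{(j)}$ to this cofree coalgebra, and $\sigma$ kills $\LL^{(j-1)}$. By (\ref{cob}) and induction on $m$, it sends $\Cor(u_j,a_1,\dots,a_m)$ to the class of the word $a_1|\dots|a_m$. So $\sigma$ is surjective.

Suppose $\sigma(x)=0$. The element $x$ is defined on the complement $U\subset Y\times\mathbb A^1$ of finitely many disjoint sections $u_j=a$, where $Y$ is a model of $K(u_1,\dots,u_{j-1})$. We show that $x$ comes from $Y$.

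Let $V$ be a Hodge--Tate variation on $U$. Trivialize $V\otimes\mathcal O$ by splitting the weight filtration with the Hodge filtration. Along the fibres of $U\to Y$ the connection becomes $d+\sum N_a\,d\log(u_j-a)$, with constant nilpotent operators $N_a$. The fibrewise flat sections are the vectors killed by all $N_a$. They span a subvariation which is pulled back from $Y$.

Apply this to the regular representation of the unipotent Tannakian group of $U$. The functions invariant under the subgroup generated by the $N_a$ are then exactly those coming from $Y$. A closed subgroup of a unipotent group is determined by its invariant functions. Hence the $N_a$ generate the kernel of the map from the Tannakian Lie algebra of $U$ to that of $Y$. The map $\sigma$ is dual to the map from the free Lie algebra on the $N_a$. Therefore $x\in\LL^H(Y)$.

So $x$ equals its restriction to a further section $u_j=a'$ with $a'\in S_{j-1}$. This restriction lies in $\LL^{(j-1)}$, and the claim follows.

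The cohomology of a cofree Lie coalgebra consists of $\Q$ and the cogenerators. These lift to the cocycles $[u_j-a]$. By the Hochschild--Serre spectral sequence and induction on $j$, the cohomology of $\LL'/\LL(K)$ has the basis
$$[u_{j_1}-a_1]\wedge\dots\wedge[u_{j_p}-a_p],\qquad j_1<\dots<j_p,\quad a_s\in S_{j_s-1}.$$
The corresponding logarithmic forms are linearly independent, as one sees by taking residues in $u_{N-1}$, then in $u_{N-2}$, and so on. So $d\log$ is injective on cohomology. It is surjective by the definition of $O^\bullet$. \qed

\medskip
{\bf 3. The projective bundle formula}. Now let $E=E_q$ be the tautological vector space over $K_q$, so that $K'$ is the function field of $B_q(\PP^{N-1})$. We get objects $\LL'_q$, $C'_q=\Lambda^\bullet\LL'_q$ and $O_q^\bullet$, compatible with the face maps. Here the subscript is the simplicial degree.

Let $\lambda_s\in E_q^*$ be the first coordinate in the $s$-th frame. Then $h=[\lambda_1/\lambda_0]\in C'_1$ is a cocycle of weight $1$ and total degree $2$. We give total complexes the Alexander--Whitney product, which uses only face maps.

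\begin{lemma}\label{acyclic}
Fix $a\ge0$ and put $T_q=\Lambda^a\LL(K_q)$. For $0\le j<N$, multiplication by $h^j$ is an isomorphism
$$H^*(T_\bullet,\partial)\lra H^{*+j}(T_\bullet\otimes O^j_\bullet,\partial).$$
\end{lemma}

{\bf Proof}. Let $\widetilde O^\bullet\subset\Omega^\bullet_{K(E)/K}$ be the $\Q$-algebra generated by the forms $d\log\lambda$. Contraction with the Euler vector field gives exact sequences
$$0\lra O^j\lra\widetilde O^j\lra O^{j-1}\lra0 .$$
A $q$-cocycle $x$ of $T_\bullet\otimes O^{j-1}_\bullet$ lifts to $\pm x\wedge d\log\lambda_q$. The coboundary of this lift is $\pm x\cdot h$. So it suffices to show that $T_\bullet\otimes\widetilde O^j_\bullet$ is acyclic for $0<j<N$.

By the Brieskorn decomposition [OT], $\widetilde O^j$ is the direct sum of the Steinberg modules of the $j$-dimensional subspaces of $E^*$. By the Solomon--Tits theorem, it therefore has a natural finite right resolution by spaces freely spanned by flags
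$$0\ne L_1\subsetneq\dots\subsetneq L_p\subset E^*,\qquad\dim L_p=j .$$
Fix the dimensions of the $L_s$, and let $\Phi_q$ be the set of such flags in $E_q^*$. It suffices to show that $T_\bullet\otimes\Q[\Phi_\bullet]$ is acyclic.

An element of $\Phi_q$ is an equivariant rational map from $G^{q+1}$ to a flag variety. It is not constant, since $0<j<N$. So the set $S\subset\{0,\dots,q\}$ of frames on which it depends is nonempty. The face maps only insert frames on which it does not depend. Hence $T_\bullet\otimes\Q[\Phi_\bullet]$ is a direct sum of complexes of the form
$$P^q=\bigoplus_{S\subset\{0,\dots,q\},\ |S|=p'}T_q,\qquad\partial(x,S)=\sum_s(-1)^s(d^sx,\,d^sS),\qquad p'\ge1 .$$
Filter $P^\bullet$ by $b=q-\min S$. This filtration is finite in each degree. Inserting a frame before $\min S$ preserves $b$, and every other insertion increases it. So the graded quotients are sums of complexes
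$$T_b\lra T_{b+1}\lra\cdots,\qquad\text{with differential }\ \partial'=\sum_{s=0}^e(-1)^sd^s\ \text{ on }T_{b+e}.$$
None of these insertions changes the last frame.

For $g\in G(\Q)$, let $\kappa$ be restriction to the locus where the first frame equals the last frame times $g$. Then $\kappa d^0={\rm id}$, and $\kappa d^s=d^{s-1}\kappa$ for $1\le s\le e$. Suppose $\partial'x=0$. The element $x$, its faces and this relation are defined on certain dense open sets. Choose $g$ so that the loci in question meet these sets. Applying $\kappa$ gives $x=\partial'\kappa x$ if $e>0$, and $x=0$ if $e=0$. \qed

\begin{proposition}\label{bundle}
The map $\bigoplus_{j=0}^{N-1}\Tot C(K_\bullet)\cdot h^j\to\Tot C'_\bullet$ is a quasi-isomorphism.
\end{proposition}

{\bf Proof}. Filter $C(K_q)$ and $C'_q$ by the powers of the ideals generated by $\LL(K_q)$. The filtrations are finite in each weight. The $a$-th graded quotient of $C(K_q)$ is $\Lambda^a\LL(K_q)$, with zero differential. That of $C'_q$ is
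$$\Lambda^a\LL(K_q)\otimes\Lambda^\bullet(\LL'_q/\LL(K_q)),$$
with the differential acting on the second factor. By Lemma \ref{fibre} we may replace this factor by $O^\bullet_q$. Now apply Lemma \ref{acyclic}. \qed

\medskip
{\bf 4. Proof of Theorem \ref{universal}(i)}. By Proposition \ref{bundle} there are unique classes $c^{(j)}\in H^{2j}\Tot C(K_\bullet,j)$ such that
\begin{equation}\label{groth}
h^N+c^{(1)}h^{N-1}+\dots+c^{(N)}=0 .
\end{equation}
Apply the multiplicative map $d\log$, now with values in $\cA^\bullet$. By Lemma \ref{generic}, (\ref{groth}) becomes a relation in the equivariant cohomology $H^*_G(\PP^{N-1},\C)$, with coefficients in $H^*(BG,\C)$.

The linear form $\lambda_0$ trivializes $\mathcal O(1)$ at the generic point of $B_0(\PP^{N-1})$, and $\lambda_1/\lambda_0$ is its transition function. So $h$ goes to $\pm2\pi{\rm i}\,c_1(\mathcal O(1))$. By the topological projective bundle formula, $d\log c^{(n)}$ is $\pm(2\pi{\rm i})^n$ times the $n$-th Chern class.

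Since $H^{2n-1}(BG,\R)=0$, a class in $H^{2n}_\cD(BG,\R(n))$ is determined by the de Rham class of its $\Fil^n$-component. For $R(c^{(n)})$ this is $-d\log c^{(n)}$. So, for the appropriate sign, every cocycle $c$ representing $\pm c^{(n)}$ satisfies (i). \qed

\section{Proofs}

{\bf 1. Proof of Proposition \ref{extension}}. Let $\iota$ be the involution $t\mapsto-t$. Put
$$\cT(m)=\{\omega\in\cA^\bullet(U)[t,dt]:\ \omega|_{t=1}\in\Fil^m,\ \ \iota^*\bar\omega=(-1)^m\omega\}.$$
The sum of the $\cT(m)$ is a commutative differential graded algebra. For $\omega=dt\wedge\omega'+\omega''$ in $\cT(m)$ set
$$J(\omega)=\Bigl(\frac12\int_{-1}^1\omega'\,dt,\ -\omega|_{t=1}\Bigr)\in\cD(U,m).$$
We have $\frac12(\omega|_{t=1}-\omega|_{t=-1})=\pi_m(\omega|_{t=1})$. So Stokes' formula gives $DJ=-Jd$.

Let $V$ be a Hodge--Tate variation, with ${\rm gr}^W_{-2p}V=V_p\otimes\Q(p)$. The Hodge filtration splits the weight filtration. Using $\Q(p)\subset\C$, this gives a holomorphic frame
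$$s:\bigoplus V_p\otimes\mathcal O\lra V\otimes\mathcal O.$$
By Griffiths transversality, the connection matrix in this frame maps $V_p$ to $V_{p+1}$. Its entries are logarithmic holomorphic $1$-forms.

Define a second frame by $s'(v)=(-1)^p\overline{s(v)}$ for $v\in V_p$. It agrees with $s$ on the graded quotients. So $s'=s\,e^{-2\Psi}$ for a unique smooth matrix $\Psi$ which strictly increases $p$.

Let $\Omega$ be the connection matrix on $[-1,1]\times U(\C)$ in the frame $s_t=s\,e^{(t-1)\Psi}$. It is polynomial in $t$, and its $dt$-component is $\Psi$. The conjugation which exchanges $s$ and $s'$ takes $s_t$ to $s_{-t}$. Hence the entries of $\Omega$ from $V_0$ to $V_m$ lie in $\cT^1(m)$. For $m\ge2$ they vanish at $t=\pm1$.

The matrix $\Omega$ commutes with morphisms and pull-backs, and it is a derivation with respect to tensor products. So its entries define functorial maps $\theta:\LL_m^H(U)\to\cT^1(m)$. We extend them multiplicatively to $\Lambda^\bullet\LL^H(U)$. The flatness equation $d\Omega+\Omega\wedge\Omega=0$ says that $d\theta=-\theta\delta$. Therefore $R=J\theta$ is a morphism of complexes.

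For the Kummer variation of $g$, the only entry of $\Psi$ is $\log|g|$. So $\theta[g]=\theta(g)$, and the $\Fil^n$-component of $R$ is $-d\log$.

It remains to compute $\theta(\ell_m(z))$. Define polynomials $b_k(t)$ by
$$\sum_{k\ge0}b_k(t)x^k=-2\,\frac{e^{(t+1)x}-1}{e^{2x}-1}.$$
Then $b_1=(1-t^2)/2$, and for $k\ge1$
\begin{equation}\label{bk}
b_k(\pm1)=0,\qquad b_{k+1}'=b_k-\beta_{k+1}.
\end{equation}
Put $\theta_1=-\theta(1-z)$, and for $m\geq2$ put
$$\theta_m=\hL_m(z)\,dt+\sum_{k=1}^{m-1}b_k(t)\,\hL_{m-k,k}(z).$$
By [G, s.\ 4.1],
$$d\hL_2=\log|z|\,{\rm i}\,d\arg(1-z)-\log|1-z|\,{\rm i}\,d\arg z,$$
$$d\hL_m=\hL_{m-1}\,{\rm i}\,d\arg z-\sum_{k=2}^{m-1}\beta_k\hL_{m-k,k}\qquad(m\geq3).$$
Together with (\ref{bk}), these equations show that $d\theta_m$ and $-\theta_{m-1}\wedge\theta(z)$ have the same $dt$-component.

Suppose by induction that $\theta(\ell_{m-1}(z))=\theta_{m-1}$. Then $\theta(\ell_m(z))-\theta_m=u\,dt+w(t)$, where $u$ does not depend on $t$, $w(\pm1)=0$, and $\partial w/\partial t=du$. This forces $w=0$ and $du=0$.

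The relevant entry of $\Psi$ is a polynomial in $\log z$, the ${\rm Li}_k(z)$ and their conjugates. Each of its monomials contains some ${\rm Li}_k(z)$ or its conjugate. So it tends to zero as $z\to0$ along the positive axis, and so does $\hL_m(z)$. Hence $u=0$ and $\theta(\ell_m(z))=\theta_m$.

Finally, (\ref{bk}) and integration by parts show that the numbers $-\frac12\int_{-1}^1b_kt^{p-1}dt$, $k\ge1$, satisfy (\ref{rec}). So they equal $\beta_{k,p}$. Therefore $J(\theta_m\wedge\theta(g_1)\wedge\dots\wedge\theta(g_j))$ is (\ref{r1}), and $J(-\theta(g_1)\wedge\dots\wedge\theta(g_n))$ is (\ref{r2}). \qed

\medskip
{\bf 2. Reduction to classical polylogarithms}. We use the following known results. In them $K$ is purely transcendental and finitely generated over $\Q$.

\begin{itemize}
\item[(W1)] ([S]; see [GR, s.\ 1.2].) For every infinite field $F$, the group $\cB_2(F)$ is the quotient of $\Q[F\setminus\{0,1\}]$ by the five-term relations. The kernel of $\delta$ on it is $K_3^{\rm ind}(F)$.
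\item[(W2)] ([G1], [GR].) For $m=2,3$ the elements $\ell_m(f)$ span $\LL_m(K)$.
\item[(W3)] ([KRS1, Theorems B and C.c].) The kernel of $\delta$ on $\cB_3(\Q)$ is a quotient of $K_5(\Q)$. The cited theorems state this for the explicitly presented group $B_3$. That group maps onto $\cB_3$ compatibly with $\delta$, and the target of $\delta$ is the same for both by (W1).
\item[(W4)] ([D], [Ga, Theorem 17], [GR, ss.\ 1.2, 2].) The rule $\{y\}_2\wedge\{x\}_2\mapsto\Cor(1,y,0,0,x)$ gives a well defined surjection $\Lambda^2\cB_2(K)\to\LL_4(K)/\ell(\cB_4(K))$.
\end{itemize}
The last two results are needed only for the degree $i=n-3$.

\begin{lemma}\label{low}
The map $\ell:\Gamma(K,n)\to C(K,n)$ is injective in degrees $\ge n-2$. Its cokernel has no cohomology in degrees $\ge n-3$.
\end{lemma}

{\bf Proof}. For the first assertion we need injectivity on $\cB_2(K)$ and $\cB_3(K)$. If $\ell$ is injective in weight $m-1$, its kernel on $\cB_m(K)$ lies in $\ker\delta$. This last kernel is the same for $K$ and for $\Q$.

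For $m=2$ it vanishes, by (W1) and $K_3(\Q)=0$. For $m=3$ it has dimension at most one, by (W3) and Borel's theorem. It contains $\{-1\}_3$. The image of this element under $\ell$ is nonzero, because $R$ sends it to $\hL_3(-1)=-\frac34\zeta(3)$. This proves the first assertion.

Let $I=\LL(K)/\LL_1(K)$, with the induced cobracket $\bar\delta$. Filter the cokernel of $\ell$ by the number of factors of weight one. The graded quotients are the complexes
$$\Bigl(I_w/\ell(\cB_w)\stackrel{\bar\delta}{\lra}(\Lambda^2I)_w\stackrel{\bar\delta}{\lra}(\Lambda^3I)_w\lra\cdots\Bigr)\otimes\Lambda^{n-w}K^*,\qquad2\le w\le n.$$
The term $(\Lambda^aI)_w$ sits in degree $n-w+a$, and it vanishes unless $w\ge2a$. So we must check exactness when $w-a\le3$, that is, at
$$(a,w)=(1,2),\ (1,3),\ (1,4),\ (2,4),\ (2,5),\ (3,6).$$
The first two terms vanish by (W2). For the others we use the formula
\begin{equation}\label{two}
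\bar\delta\Cor(1,y^{-1},\underbrace{0,\dots,0}_{w-2},x)=\sum_{j=2}^{w-2}\ell_j(y)\wedge\ell_{w-j}(x).
\end{equation}
To check it, note that a correlator with at most one nonzero entry vanishes in $I$. So in a surviving term of (\ref{cob}) both factors have two nonzero entries, and the repeated entry is nonzero. If the repeated entry is $x$ or $y^{-1}$, one factor has weight one. The terms in which the first entry is repeated give (\ref{two}).

For $w=4$, formula (\ref{two}) shows that the surjection in (W4), followed by $\bar\delta$, is minus the isomorphism $\Lambda^2\cB_2\to\Lambda^2I_2$. So $I_4/\ell(\cB_4)\to\Lambda^2I_2$ is bijective. This settles $(1,4)$ and $(2,4)$. It also shows that $I_4\otimes I_2$ maps onto $\Lambda^3I_2$, which settles $(3,6)$.

For $w=5$, the right side of (\ref{two}) is $\ell_2(y)\wedge\ell_3(x)+\ell_3(y)\wedge\ell_2(x)$. Inverting $y$ changes the sign of the first term only. So both terms are coboundaries. By (W2) they span $(\Lambda^2I)_5$, which settles $(2,5)$. \qed

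\medskip
{\bf Proof of Theorem \ref{universal}(ii)}. Take the cocycle $c$ of s.\ 3.4. The component $c_n\in\Lambda^nK_n^*$ lies in the image of $\ell$.

Suppose that $c_{q-1}$ lies in the image of $\ell$, where $q\le n+3$. Then so does $\delta c_q=\pm\partial c_{q-1}$. Since $c_q$ has degree at least $n-3$, Lemma \ref{low} gives $c_q=\ell(\gamma_q)+\delta b$ for some $\gamma_q$ and $b$. Subtract from $c$ the total coboundary of $\pm b$. This replaces $c_q$ by $\ell(\gamma_q)$ and leaves the earlier components unchanged.

After this has been done for all $q\le n+3$, we have $\ell(\delta\gamma_q\mp\partial\gamma_{q-1})=0$. This is an identity in degree at least $n-2$, where $\ell$ is injective. \qed

\medskip
{\bf 3. Proof of Theorem \ref{main}(a)}. Put $q=2n-i$, so that $q\le n+3$, and let $\xi\in K_q(F)$. Its Hurewicz image comes from $H_q(GL_N(F),\Q)$ for some $N\ge n$. Take $c$ and the $\gamma_p$ from Theorem \ref{universal}, and write each $\gamma_p$ as a finite sum of symbols $\{f\}_m\otimes g_1\wedge\dots\wedge g_j$.

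Let $c^\cD$ be a cocycle on $B_\bullet$ representing the universal Chern class. By Lemma \ref{generic}, with $Q>2n+1$, we can choose $U_\bullet$ so small that:
\begin{itemize}
\item all functions $f$, $1-f$ and $g_s$ occurring in $\gamma_p$ are units on $U_p$;
\item $R(c)$ is defined on $U_\bullet$ and is cohomologous there to $c^\cD$.
\end{itemize}
By the same lemma, the Hurewicz image of $\xi$ is represented by a cycle $\sum n_\nu[x_\nu]$ with $x_\nu\in U_q(F)$. Evaluating the functions at these points, put
$$\gamma=\sum n_\nu\,\gamma_q(x_\nu)\in\Gamma^i(F,n).$$

The identity $\delta\gamma_q=\pm\partial\gamma_{q-1}$ survives evaluation at $x_\nu$. Indeed, the local ring of $U_q$ at $x_\nu$ is regular. A regular system of parameters gives a chain of discrete valuations with uniformizers. The resulting specializations of $\cB_m$ and of the multiplicative group agree with evaluation on units. Since $\sum n_\nu[x_\nu]$ is a cycle, it follows that $\delta\gamma=0$.

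By Proposition \ref{extension},
$$r(\gamma)=\sum n_\nu\,x_\nu^*R(c_q).$$
This is cohomologous to $\sum n_\nu x_\nu^*c^\cD_q$, which by definition represents the $n$-th Deligne Chern class of $\xi$. Since $q>0$, that class is a nonzero rational multiple of $r_B(\xi)$. \qed

\medskip
{\bf Remark}. For any $1\le i\le n$, the same argument with $c_q$ in place of $\gamma_q$ represents $r_B(\xi)$ by a cocycle made of correlators with entries in $F$.

\medskip
{\bf 4. Proof of Theorem \ref{main}(b)}. We must show that the image of $r$ is contained in that of $r_B$.

We work in the derived category of presheaves of $\Q$-vector spaces on connected smooth affine $\Q$-schemes. Let $\cM(n)$ be a complex of presheaves computing motivic cohomology. Let $\cD^+(n)\subset\cD(n)$ be the invariants of the de Rham involution, which is complex conjugation on both points and coefficients. By [HS], Beilinson's regulator is induced by morphisms $\cM(n)\to\cD^+(n)$ which are multiplicative on cohomology. Let $\cE$ be the cone in weight $n$.

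Write $\Q[Y]$ for the presheaf freely generated by the maps to $Y$, and put $\GG=\mathcal O^*\otimes\Q$. Let $P=\PP^1\setminus\{0,1,\infty\}$.

\begin{lemma}\label{cancel}
Let $Y$ be ${\rm Spec}\,\Q$, $P$ or $M_{0,5}$. Let $\mathcal H$ be $\cM$ or $\cD^+$, and let $0\le j\le n$. Then
$$\Hom\bigl(\Q[Y]\otimes\Lambda^j\GG,\ \mathcal H(n)[p]\bigr)=H^{p-j}(Y,\mathcal H(n-j)),$$
compatibly with the regulator and with maps of $Y$. The morphism corresponding to a class $\alpha$ restricts to $\alpha\cup\{t_1,\dots,t_j\}$ on $Y\times\mathbb G_m^j$.
\end{lemma}

{\bf Proof}. For an abelian group $A$, the bar complex $\Q[A^\bullet]$ has homology $\Lambda^\bullet(A\otimes\Q)$. The first Eulerian idempotent cuts out a functorial direct summand, the Harrison complex [L, s.\ 4.5]. It is a resolution of $A\otimes\Q$. So $\GG$ has a projective resolution by direct summands of the presheaves $\Q[\mathbb G_m^a]$, $a\ge1$.

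For both theories, the cohomology of $Y\times\mathbb G_m^a$ is the tensor product of that of $Y$ with the exterior algebra on $\{t_1\},\dots,\{t_a\}$. Hence the cohomology groups of the terms of this resolution form the cohomology of $Y$, tensored with the dual of the Harrison complex of the algebra $H_*(S^1,\Q)$. This algebra is free graded commutative on one generator. So the dual complex has one-dimensional cohomology, spanned by $\{t_1\}$ at $a=1$.

Now resolve $\GG^{\otimes j}$ by the $j$-th tensor power of this resolution. In the resulting spectral sequence, only the classes $\alpha\cup\{t_1,\dots,t_j\}$ survive to the second page. The sequence converges, since all the groups vanish in negative degrees for these $Y$. The symmetric group acts on $\{t_1,\dots,t_j\}$ by the sign. So all these classes belong to the summand $\Lambda^j\GG$. \qed

\medskip
Consider the following complex $\Gamma'$ of presheaves, in degrees $n-2$, $n-1$, $n$:
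$$\bigl(\Q[P]\otimes\Lambda^{n-3}\GG\bigr)\oplus\bigl(\Q[M_{0,5}]\otimes\Lambda^{n-2}\GG\bigr)\lra\Q[P]\otimes\Lambda^{n-2}\GG\lra\Lambda^n\GG .$$
Negative exterior powers are zero. The differential is given by the formulas for $\delta$ on the terms with $P$, and by the five-term relation on the term with $M_{0,5}$.

Formulas (\ref{r1}) and (\ref{r2}), extended by zero on the term with $M_{0,5}$, define a morphism $r:\Gamma'\to\cD^+(n)$. It commutes with the differentials by the main theorem of [G]. Let $e:\Gamma'\to\cE$ be its composition with the map to the cone. Let $\varepsilon:\Gamma'\to\Lambda^{n-3}\GG[2-n]$ be the map induced on the first summand by $P\to{\rm Spec}\,\Q$.

\begin{lemma}\label{factor}
The morphism $e$ factors through $\varepsilon$.
\end{lemma}

{\bf Proof}. We treat the terms of $\Gamma'$ from right to left, using Lemma \ref{cancel} and the long exact sequence of the cone. Recall that $K_2(\Q)$, $K_3(\Q)$ and $K_4(\Q)$ vanish rationally.

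The restriction of $r$ to $\Lambda^n\GG[-n]$ is an element of $H^0({\rm Spec}\,\Q,\cD^+(0))=\R$. By the second component of (\ref{r2}) it equals $\pm1$. So it comes from $\cM(n)$, and $e$ vanishes on this subcomplex.

The group of morphisms from the middle term to $\cE$ is the second term of an exact sequence
$$H^1(P,\cD^+(2))\lra\ *\ \lra H^2(P,\cM(2))\lra H^2(P,\cD^+(2)).$$
The first group consists of the imaginary constants fixed by conjugation, so it is zero. The third consists of the classes $\{a,z\}+\{b,1-z\}$ with $a,b\in\Q^*\otimes\Q$. The regulator is injective on it, because $\log|\cdot|$ is injective on $\Q^*\otimes\Q$. So this group of morphisms vanishes. Hence $e$ factors through the quotient of $\Gamma'$ given by its term of degree $n-2$.

There are no nonzero morphisms from the summand with $M_{0,5}$ to $\cE$, because
$$H^0(M_{0,5},\cD^+(2))=0,\qquad H^1(M_{0,5},\cM(2))=H^1({\rm Spec}\,\Q,\cM(2))=0.$$

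For the remaining summand, the localization sequence gives
$$H^2(P,\cM(3))=H^2({\rm Spec}\,\Q,\cM(3))\oplus H^1({\rm Spec}\,\Q,\cM(2))^{2}=0.$$
So every morphism from it to $\cE$ comes from $H^1(P,\cD^+(3))=\R$. This group is pulled back from ${\rm Spec}\,\Q$. \qed

\medskip
Now let $\gamma\in\Gamma^i(F,n)$ be a cocycle with $i\ge n-2$. It lifts to a cocycle $\gamma'$ of $\Gamma'(F)$. This is clear for $i\ge n-1$, and for $i=n-2$ it follows from (W1).

We may assume that $\varepsilon(\gamma')=0$. Indeed, $\rho=[4]-4[2]-4[-2]$ vanishes in $\cB_3(F)$ and has degree $-7$. For any $\omega\in\Lambda^{n-3}F^*$, (W1) lets us complete $\rho\otimes\omega$ by five-term relations to a cocycle of $\Gamma'(F)$. This cocycle maps to zero in $\Gamma(F,n)$, and to $-7\omega$ under $\varepsilon$. We add it to $\gamma'$ with $\omega=\varepsilon(\gamma')/7$.

The field $F$ is a filtered union of smooth finitely generated $\Q$-algebras. So $\gamma'$ comes from a cocycle in $\Gamma'(U)$ killed by $\varepsilon$, for some smooth affine $U$ with a map ${\rm Spec}\,F\to U$. By Lemma \ref{factor}, the class of $r(\gamma')$ maps to zero in $H^i(U,\cE)$. It is therefore the regulator of a class in $H^i(U,\cM(n))$. Pulling back to $F$, we find that $r(\gamma)$ lies in the image of $r_B$. Together with part (a), this proves Theorem \ref{main}. \qed

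\begin{thebibliography}{CMRR}
\bibitem[B]{B} A. Beilinson, {\it Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem[Bo]{Bo} V. Bolbachan, {\it On Goncharov's conjecture in next to Milnor degree}, arXiv:2404.06271.
\bibitem[Bu]{Bu} J. I. Burgos, {\it A $C^\infty$ logarithmic Dolbeault complex}, Compositio Math. 92 (1994).
\bibitem[CMRR]{CMRR} S. Charlton, A. Matveiakin, D. Radchenko, D. Rudenko, {\it The Hopf algebra of formal multiple polylogarithms}, arXiv:2411.15071.
\bibitem[D]{D} N. Dan, {\it Sur la conjecture de Zagier pour $n=4$. II}, arXiv:1101.1557.
\bibitem[Ga]{Ga} H. Gangl, {\it Multiple polylogarithms in weight 4}, arXiv:1609.05557.
\bibitem[G]{G} A. B. Goncharov, {\it Explicit regulator maps on polylogarithmic motivic complexes}, arXiv:math/0003086.
\bibitem[G1]{G1} A. B. Goncharov, {\it Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).
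\bibitem[G2]{G2} A. B. Goncharov, {\it Polylogarithms and motivic Galois groups}, Proc. Sympos. Pure Math. 55, Part 2 (1994).
\bibitem[G3]{G3} A. B. Goncharov, {\it Explicit construction of characteristic classes}, Adv. Soviet Math. 16 (1993).
\bibitem[G4]{G4} A. B. Goncharov, {\it Hodge correlators}, J. Reine Angew. Math. 748 (2019); {\it Hodge correlators II}, Moscow Math. J. 10 (2010).
\bibitem[GR]{GR} A. B. Goncharov, D. Rudenko, {\it Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.
\bibitem[HY]{HY} R. Hain, J. Yang, {\it Real Grassmann polylogarithms and Chern classes}, Math. Ann. 304 (1996).
\bibitem[HS]{HS} A. Holmstrom, J. Scholbach, {\it Arakelov motivic cohomology I}; J. Scholbach, {\it Arakelov motivic cohomology II}, J. Algebraic Geom. 24 (2015).
\bibitem[J1]{J1} R. de Jeu, {\it Zagier's conjecture and wedge complexes in algebraic $K$-theory}, Compositio Math. 96 (1995).
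\bibitem[J2]{J2} R. de Jeu, {\it Towards regulator formulae for curves over number fields}, arXiv:math/9811192.
\bibitem[KRS1]{KRS1} A. Kupers, D. Rudenko, I. Sierra, {\it The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.
\bibitem[KRS2]{KRS2} A. Kupers, D. Rudenko, I. Sierra, {\it Mixed Tate motives over number fields}, arXiv:2608.26392.
\bibitem[L]{L} J.-L. Loday, {\it Cyclic homology}, Springer, 1992.
\bibitem[OT]{OT} P. Orlik, H. Terao, {\it Arrangements of hyperplanes}, Springer, 1992.
\bibitem[S]{S} A. Suslin, {\it $K_3$ of a field, and the Bloch group}, Proc. Steklov Inst. Math. 183 (1991).
\end{thebibliography}
\end{document}
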